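\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true, citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{exa}[equation]{Example}
\newtheorem{prob}{Problem}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\U}{\operatorname{U}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title[Hearing a symmetric space of the compact type]{On hearing the local geometry of a symmetric space of the compact type}
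\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Symmetric spaces of the compact type, such as round spheres and semisimple Lie groups with bi-invariant metrics, are natural candidates for manifolds that can be recognized from their Laplace spectra. It has been an open problem whether a closed manifold isospectral to such a space must at least be locally isometric to it.

We show that the answer is no. For every $n\geq 1$, the semisimple group $\Sp(n)\times\SO(2n+2)$ and the unitary group $\U(2n+1)$ carry isospectral bi-invariant metrics. Thus the spectrum of a compact Lie group determines neither its Lie algebra nor whether it is semisimple. The isospectrality descends to many homogeneous quotients. In this way we obtain simply-connected manifolds that are isospectral to manifolds with arbitrarily large first Betti number and, for every $k$, isospectral $k$-connected manifolds with different Betti numbers.
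\end{abstract}

\maketitle

\section{Introduction and Proof of the Main Theorem}

Two closed Riemannian manifolds are \emph{isospectral} if their Laplace operators on functions have the same eigenvalues with the same multiplicities. Equivalently, they have the same \emph{heat trace}
$$Z_M(t)=\Tr(e^{-t\Delta_M}),\qquad t>0.$$
Since the work of Gordon \cite{Gordon} it has been known that isospectral closed manifolds can have different local geometry. One might still expect the most symmetric positively curved spaces to be recognizable. Recall that a compact symmetric space is of the \emph{compact type} if its universal cover has no Euclidean factor or, equivalently, if its Ricci curvature is positive. The question of how far these spaces are spectrally determined goes back to the study of the round sphere \cite{BGM, Tanno1}, and it motivates \cite{GS, GSS}. Its local form is the following.

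\begin{prob}\label{prob:Symmetric}
Let $M$ be a symmetric space of the compact type. Must every closed Riemannian manifold isospectral to $M$ be locally isometric to $M$?
\end{prob}

There is a good deal of evidence for a positive answer. Round spheres of dimension at most six are determined by their spectra \cite{Tanno1}, and in every dimension the round metric is spectrally isolated \cite{Tanno2}. Liu and Xu have recently shown that complex projective space is determined by its spectrum among K\"ahler manifolds \cite{LX}. Gordon and Sutton proved that any family of mutually isospectral compact symmetric spaces is finite \cite{GS}. Among the left-invariant metrics on a fixed compact Lie group, a bi-invariant metric admits no isospectral deformation \cite{Schueth2} and is in fact spectrally isolated \cite{GSS}; on $\Sp(n)$ it is spectrally unique \cite{Lauret}.

The published counterexamples in this area do not address Problem~\ref{prob:Symmetric}. Isospectral spherical space forms \cite{Ikeda, CL} and the pairs produced by Sunada's method \cite{Sunada} are locally isometric. The locally non-isometric examples of Schueth \cite{Schueth1, Schueth2}, Sutton \cite{Sutton} and An, Yu and Yu \cite{AYY} are not symmetric spaces. In particular, the following question about Lie groups has remained unanswered.

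\begin{prob}\label{prob:Lie}
Does the spectrum of a bi-invariant metric on a compact connected Lie group determine the Lie algebra of the group? Does it determine whether the group is semisimple?
\end{prob}

We answer both problems in the negative (Theorem~\ref{thm:Main} and Corollary~\ref{cor:Main}). The smallest of our examples is the nine-dimensional pair consisting of $\U(3)$ and $\SU(2)\times\SO(4)$. The same mechanism gives isospectral homogeneous spaces with very different topology (Corollaries~\ref{cor:Pi1} and \ref{cor:Connected}).

We first describe the metrics in Section~\ref{SubSec:Metrics}. The results are stated in Section~\ref{SubSec:Results}, and in Section~\ref{SubSec:Proof} we deduce the main theorem from three statements that are proved in the body of the paper.

\subsection{Bi-invariant Metrics and Their Heat Invariants}\label{SubSec:Metrics}
For a bi-invariant metric of scalar curvature $s$ on a compact Lie group $G$, one has (cf.\ \cite{Fegan})
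$$Z_G(t)\sim \vol(G)\,(4\pi t)^{-\dim G/2}\,e^{st/6}\qquad (t\to0).$$
So the heat invariants record only the dimension, the volume and the scalar curvature, and they leave room for two different Lie algebras to sound alike.

We realize $\Sp(n)$ as the subgroup of $\U(2n)$ preserving the bilinear form with matrix $\left(\begin{smallmatrix}0&I\\-I&0\end{smallmatrix}\right)$. Throughout, the classical groups carry the bi-invariant metrics given by
\begin{equation}\label{eqn:Metrics}
\langle X,Y\rangle=
\begin{cases}
-\Tr(XY) & \text{on } \mathfrak{u}(2n+1),\\
-\frac12\Tr(XY) & \text{on } \mathfrak{sp}(n) \text{ and } \mathfrak{so}(2n+2).
\end{cases}
\end{equation}
With this normalization, the usual angle coordinates on the maximal torus are orthonormal in all three cases. Products carry the product metric. A quotient $G/H$ carries the \emph{normal} metric, for which $G\to G/H$ is a Riemannian submersion.

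The Ricci tensor of a bi-invariant metric is $-\frac14$ times the Killing form. Therefore
\begin{equation}\label{eqn:Ricci}
\Ric=
\begin{cases}
(n+1)\langle\cdot,\cdot\rangle & \text{on } \mathfrak{sp}(n),\\
n\langle\cdot,\cdot\rangle & \text{on } \mathfrak{so}(2n+2),\\
(n+\frac12)\langle\cdot,\cdot\rangle & \text{on } \mathfrak{su}(2n+1),\\
0 & \text{on the center of } \mathfrak{u}(2n+1).
\end{cases}
\end{equation}
Both $\U(2n+1)$ and $\Sp(n)\times\SO(2n+2)$ thus have dimension $(2n+1)^2$ and scalar curvature $2n(n+1)(2n+1)$.

\subsection{Can You Hear a Euclidean Factor?}\label{SubSec:Results}
The group $\U(n)\times\U(1)$ embeds in both of our groups, by
\begin{align*}
\iota(A,\zeta)&=\diag(A,\overline{A},\zeta)\in\U(2n+1),\\
\iota'(A,\zeta)&=\big(\diag(A,\overline{A}),\ \diag(A,\zeta)_{\R}\big)\in\Sp(n)\times\SO(2n+2).
\end{align*}
Here $B_\R$ denotes $B\in\U(n+1)$ regarded as an orthogonal transformation of $\C^{n+1}=\R^{2n+2}$. Our main result is as follows.

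\begin{thm}\label{thm:Main}
Let $n\geq1$, and equip $G=\U(2n+1)$ and $G'=\Sp(n)\times\SO(2n+2)$ with the metrics of Equation~\ref{eqn:Metrics}.
\begin{enumerate}
\item $G$ and $G'$ are isospectral.
\item For every closed subgroup $H\leq\U(n)\times\U(1)$, the spaces $G/\iota(H)$ and $G'/\iota'(H)$ are isospectral.
\item For $0\leq m<n$, the complex Stiefel manifold $\U(2n+1)/\U(2m+1)$ is isospectral to the Riemannian product
$$\big(\Sp(n)/\Sp(m)\big)\times\big(\SO(2n+2)/\SO(2m+2)\big)$$
of a quaternionic and a real Stiefel manifold.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:Main}
Problems~\ref{prob:Symmetric} and \ref{prob:Lie} have negative answers. More precisely:
\begin{enumerate}
\item A bi-invariant metric on a semisimple compact Lie group can be isospectral to a bi-invariant metric on a group that is not semisimple.
\item In dimension $9$, and in every dimension at least $11$, there is a symmetric space of the compact type that is isospectral to a symmetric space whose universal cover has a Euclidean factor.
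\item For every $\epsilon>0$, there is a symmetric space $(M,g)$ with $g\leq\Ric\leq(1+\epsilon)g$ that is isospectral to a manifold admitting no metric of positive Ricci curvature.
\end{enumerate}
\end{cor}

\begin{proof}
The group $G'$ is semisimple, whereas $G$ has a one-dimensional center. By Equation~\ref{eqn:Ricci} they are not locally isometric. This gives (1). For (2), take $n=1$ and, to reach dimension $9+k$ with $k\geq2$, multiply both groups by a round $S^k$. For (3), take $n\geq1/\epsilon$ and multiply both metrics by $n$. Since $\pi_1(G)\simeq\Z$, Myers' theorem excludes positive Ricci curvature on $G$.
\end{proof}

\begin{exa}
Let $n=1$. An integer vector $a>b>c$ contributes the eigenvalue $a^2+b^2+c^2-2$ to the spectrum of $\U(3)$, with multiplicity $\frac14(a-b)^2(b-c)^2(a-c)^2$. An integer vector with $a>0$ and $b>|c|$ contributes the eigenvalue $a^2+b^2+c^2-2$ to the spectrum of $\Sp(1)\times\SO(4)$, with multiplicity $a^2(b^2-c^2)^2$. The first few multiplicities are the following.
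$$
\begin{array}{c|c|c|c}
\text{eigenvalue} & \U(3) & \Sp(1)\times\SO(4) & \text{total}\\ \hline
0 & 1 & 1 & 1\\
3 & 1+1+9+9 & 4+16 & 20\\
4 & 9+9 & 9+9 & 18\\
6 & 64 & 64 & 64\\
7 & 36+36 & 36+36 & 72\\
8 & 9+9+36+36 & 9+81 & 90
\end{array}
$$
As the table shows, the isospectrality does not come from a matching of the irreducible representations of the two groups.
\end{exa}

The remaining parts of the theorem have topological consequences. Let
$$W=\SU(3)/\{\diag(z,\overline z,1): |z|=1\},$$
a simply-connected Aloff--Wallach space of dimension seven.

\begin{cor}\label{cor:Pi1}
For every $k\geq1$, there is a simply-connected normal homogeneous space of dimension $8k$ that is isospectral to a normal homogeneous space diffeomorphic to $T^k\times W^k$. In particular, a simply-connected manifold can be isospectral to a manifold with fundamental group $\Z^k$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:Main}(2) with $n=1$ and $H=\U(1)\times\{1\}$. The map $(z,A)\mapsto\diag(z,1,1)A$ is a diffeomorphism $S^1\times\SU(3)\to\U(3)$ that commutes with right multiplication by $\iota(H)$. Hence $G/\iota(H)$ is diffeomorphic to $S^1\times W$. The projection of the loop $\iota'(H)$ to $\SO(4)$ is one full rotation of a two-plane, so this loop generates $\pi_1(G')\simeq\Z_2$. By the exact homotopy sequence, $G'/\iota'(H)$ is simply-connected. Now take $k$-fold products.
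\end{proof}

An, Yu and Yu \cite{AYY} found the first simply-connected isospectral manifolds that are not homeomorphic; their examples differ in $\pi_2$. We can make the connectivity as high as we like, and we can take one of the two manifolds to be a simple Lie group.

\begin{cor}\label{cor:Connected}
For every $k\geq1$, there are isospectral $k$-connected normal homogeneous spaces with different Betti numbers. Moreover, for every $n\geq1$, the group $\SU(2n+1)$ carries a left-invariant metric that is isospectral to a simply-connected Riemannian product with second Betti number one. For $n=1$ this product is diffeomorphic to $S^3\times S^3\times S^2$.
\end{cor}

\begin{proof}
We use Theorem~\ref{thm:Main}(3). The spaces $\U(2n+1)/\U(2m+1)$ and $\Sp(n)/\Sp(m)$ are iterated bundles of spheres of dimension at least $4m+3$, so they are $(4m+2)$-connected. The space $\SO(2n+2)/\SO(2m+2)$ is $(2m+1)$-connected and has $\pi_{2m+2}\simeq\Z$ \cite[\S25]{Steenrod}. So both members of the isospectral pair are $(2m+1)$-connected, and their Betti numbers in degree $2m+2$ are $0$ and $1$, respectively. When $m=0$, the group $\SU(2n+1)$ acts simply transitively by isometries on $\U(2n+1)/\U(1)$. Finally, $\SO(4)/\SO(2)$ is the unit tangent bundle $S^3\times S^2$ of $S^3$.
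\end{proof}

\subsection{Proof of Theorem~\ref{thm:Main}}\label{SubSec:Proof}
Let $U$ be a compact connected Lie group with a bi-invariant metric. For an irreducible representation $V_\lambda$ of $U$, let $d_\lambda$ be its dimension, $\chi_\lambda$ its character, and $\kappa_\lambda$ the eigenvalue of the Laplacian on its matrix coefficients. The heat kernel of $U$, with respect to Haar probability measure, is the class function
\begin{equation}\label{eqn:Kernel}
K_U(t,u)=\sum_\lambda d_\lambda\,\chi_\lambda(u)\,e^{-t\kappa_\lambda}.
\end{equation}
Clearly $K_{U_1\times U_2}(t,(u_1,u_2))=K_{U_1}(t,u_1)K_{U_2}(t,u_2)$. We need one standard fact and two factorizations.

\begin{lem}\label{lem:Average}
If $H\leq U$ is a closed subgroup with Haar probability measure $dh$, then
$$Z_{U/H}(t)=\int_H K_U(t,h)\,dh.$$
\end{lem}

\begin{proof}
See Section~\ref{SubSec:Average}.
\end{proof}

\begin{prop}\label{prop:Factor}
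For all $t>0$ and all $h\in\U(n)\times\U(1)$, we have
$$K_G(t,\iota(h))=K_{G'}(t,\iota'(h)).$$
\end{prop}

\begin{proof}
See Section~\ref{Sec:Factor}.
\end{proof}

\begin{prop}\label{prop:Stiefel}
Let $0\leq m<n$. There is a constant $c$, independent of $t$, such that
$$Z_{\U(2n+1)/\U(2m+1)}(t)=c\,Z_{\Sp(n)/\Sp(m)}(t)\,Z_{\SO(2n+2)/\SO(2m+2)}(t).$$
\end{prop}

\begin{proof}
See Section~\ref{Sec:Stiefel}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Integrate the identity of Proposition~\ref{prop:Factor} over $H$. By Lemma~\ref{lem:Average}, the spaces $G/\iota(H)$ and $G'/\iota'(H)$ have the same heat trace. This proves (2), and (1) is the case where $H$ is trivial.

The heat trace of a closed connected manifold tends to $1$ as $t\to\infty$. So the constant in Proposition~\ref{prop:Stiefel} equals $1$. Since heat traces multiply under Riemannian products, (3) follows.
\end{proof}

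\subsection{Concluding Remarks}
Both propositions rest on an elementary device: a determinant built from even and odd functions splits into an even block and an odd block. This device is not new. The closest earlier work is that of An, Yu and Yu \cite{AYY}, who used a determinant factorization of this kind to show that $\U(2n+1)$ and $\Sp(n)\times\SO(2n+2)$ have the same dimension datum as subgroups of $\SU(4n+2)$. Their conclusion is that the two \emph{quotients} of $\SU(4n+2)$ by these subgroups are isospectral. It makes no statement about the spectra of the subgroups themselves.

The same splitting relates the unitary, orthogonal and symplectic ensembles of random matrices \cite{Rains, Forrester, EL} and the corresponding Chern--Simons partition functions \cite{GT}. Ciucu and Krattenthaler \cite{CK} and Ayyer and Behrend \cite{AB} use it to factor certain Schur functions at points of the form $(y_1,\dots,y_n,y_1^{-1},\dots,y_n^{-1})$. Determinantal expressions for the heat traces of the classical groups also occur in two-dimensional Yang--Mills theory \cite{FMS}. Our contribution is to apply the splitting to the heat kernel and to the Stiefel manifolds, and to draw the geometric conclusions above.

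Our examples of the compact type are reducible and have fundamental group $\Z_2$. They come arbitrarily close to being Einstein, but none of them is Einstein. We therefore do not settle Problem~\ref{prob:Symmetric} under the further assumption that $M$ is irreducible, simply-connected or Einstein. In particular, we say nothing about round spheres of dimension at least seven. Note also that $G$ and $G'$ are not isospectral on one-forms, since their first Betti numbers differ.

\medskip
\noindent
{\bf Structure of the Paper.}
In Section~\ref{Sec:Kernel} we prove Lemma~\ref{lem:Average} and write the heat kernels of the three families of classical groups as quotients of determinants, in a single notation. Section~\ref{Sec:Factor} contains the proof of Proposition~\ref{prop:Factor}, which is all that is needed for Problems~\ref{prob:Symmetric} and \ref{prob:Lie}. Section~\ref{Sec:Stiefel} treats the Stiefel manifolds. The root data we use are listed in Appendix~\ref{App:Roots}.

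\section{Computing the Heat Kernel of a Classical Group}\label{Sec:Kernel}

This section collects standard material in the form we need. A reference for the Peter--Weyl theorem and for Weyl's character, dimension and integration formulas is \cite{BtD}.

\subsection{The Heat Trace of a Normal Homogeneous Space}\label{SubSec:Average}
Let $U$ be as in Section~\ref{SubSec:Proof}, and let $\rho$ be half the sum of its positive roots. If $V_\lambda$ has highest weight $\lambda$, then
$$\kappa_\lambda=\|\lambda+\rho\|^2-\|\rho\|^2.$$
Since $|\chi_\lambda|\leq d_\lambda$ and $d_\lambda$ grows polynomially in $\lambda$, the series in Equation~\ref{eqn:Kernel} converges absolutely and uniformly for $t\geq t_0>0$. Hence $K_U(t,\cdot)$ is continuous. Only the trivial representation has $\kappa_\lambda=0$, so
\begin{equation}\label{eqn:Limit}
\lim_{t\to\infty}K_U(t,u)=1\qquad\text{for all } u\in U.
\end{equation}

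\begin{proof}[Proof of Lemma~\ref{lem:Average}]
The fibers of the Riemannian submersion $U\to U/H$ are totally geodesic. Therefore pull-back identifies the Laplacian of $U/H$ with the Laplacian of $U$ acting on right $H$-invariant functions. By the Peter--Weyl theorem, $V_\lambda$ contributes the eigenvalue $\kappa_\lambda$ with multiplicity $d_\lambda\dim V_\lambda^H$. The lemma follows because $\dim V_\lambda^H=\int_H\chi_\lambda(h)\,dh$.
\end{proof}

\subsection{A Determinantal Formula}
For $n\geq 0$, we attach to each of the three groups a set of indices.
$$
\begin{array}{c|c|c}
U_n & J_n & \text{rank } r=|J_n|\\ \hline
\U(2n+1) & \{0,1,2,\dots,2n\} & 2n+1\\
\Sp(n) & \{1,3,\dots,2n-1\} & n\\
\SO(2n+2) & \{0,2,\dots,2n\} & n+1
\end{array}
$$
The first index set is the disjoint union of the other two. For $x\in\R^r$, let $\tau(x)$ be the element of the standard maximal torus of $U_n$ with angles $x_1,\dots,x_r$ (Appendix~\ref{App:Roots}).

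We use two sequences of smooth $2\pi$-periodic functions of a real variable $\xi$. The first is
$$e_{2k}(\xi)=\cos k\xi\quad(k\geq0),\qquad e_{2k-1}(\xi)=\sin k\xi\quad(k\geq1).$$
The second depends on $t>0$:
$$\vartheta_j(\xi)=\sum_{k\in\Z}k^j\,e^{ik\xi-tk^2}\qquad(j\geq0),$$
where $0^0=1$. Both $e_j$ and $\vartheta_j$ have the parity of $j$:
\begin{equation}\label{eqn:Parity}
e_j(-\xi)=(-1)^je_j(\xi),\qquad \vartheta_j(-\xi)=(-1)^j\vartheta_j(\xi).
\end{equation}

\begin{lem}\label{lem:Determinant}
For each of the three groups $U_n$ with $n\geq1$, there is a constant $c\neq0$, independent of $t$ and $x$, such that
$$K_{U_n}(t,\tau(x))=c\,e^{t\|\rho\|^2}\,
\frac{\det\big(\vartheta_j(x_a)\big)_{1\leq a\leq r,\ j\in J_n}}{\det\big(e_j(x_a)\big)_{1\leq a\leq r,\ j\in J_n}}$$
whenever the denominator is non-zero.
\end{lem}

\begin{proof}
Let $\mathcal W$ be the Weyl group, and put
$$\varpi(\mu)=\prod_{\alpha>0}\langle\alpha,\mu\rangle,\qquad
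\delta(x)=\sum_{\sigma\in\mathcal W}\sgn(\sigma)\,e^{i\langle \sigma\rho,x\rangle}.$$
Weyl's formulas state that
$$d_\lambda=\frac{\varpi(\lambda+\rho)}{\varpi(\rho)},\qquad
\delta(x)\,\chi_\lambda(\tau(x))=\sum_{\sigma\in\mathcal W}\sgn(\sigma)\,e^{i\langle \sigma(\lambda+\rho),x\rangle}.$$
In each of the three cases, the lattice of weights of the maximal torus is $\Z^r$, and it contains $\rho$. So every regular $\mu\in\Z^r$ can be written in exactly one way as $\sigma(\lambda+\rho)$, with $\sigma\in\mathcal W$ and $\lambda\in\Z^r$ dominant. Moreover $\varpi(\sigma\mu)=\sgn(\sigma)\varpi(\mu)$, and $\varpi$ vanishes on singular vectors. Equation~\ref{eqn:Kernel} therefore becomes
$$\delta(x)\,K_{U_n}(t,\tau(x))=\frac{e^{t\|\rho\|^2}}{\varpi(\rho)}\sum_{\mu\in\Z^r}\varpi(\mu)\prod_{a=1}^r e^{i\mu_ax_a-t\mu_a^2}.$$
By Appendix~\ref{App:Roots}, $\varpi(\mu)$ is a non-zero constant multiple of $\det(\mu_a^{\,j})_{j\in J_n}$, and $\delta(x)$ is a non-zero constant multiple of $\det(e_j(x_a))_{j\in J_n}$. The $a$-th row of the first determinant depends only on $\mu_a$. By multilinearity we may carry out the sum over $\mu_a$ inside that row, which turns its entries into $\vartheta_j(x_a)$.
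\end{proof}

We will also use the following relation, which is immediate from Appendix~\ref{App:Roots}:
\begin{equation}\label{eqn:Rho}
\|\rho_{\U(2n+1)}\|^2=2\sum_{k=1}^nk^2=\|\rho_{\Sp(n)}\|^2+\|\rho_{\SO(2n+2)}\|^2.
\end{equation}

\section{Factoring the Heat Kernel of the Unitary Group}\label{Sec:Factor}

In this section we prove Proposition~\ref{prop:Factor}. We begin with the splitting of determinants mentioned in the introduction.

\begin{lem}\label{lem:Split}
Let $f_0,\dots,f_{2n}$ be functions on $\R$ with $f_j(-\xi)=(-1)^jf_j(\xi)$, and let
$$x=(y_1,\dots,y_n,-y_1,\dots,-y_n,y_{n+1}).$$
Then, with a sign that depends only on $n$,
$$\det\big(f_j(x_a)\big)_{\substack{1\leq a\leq 2n+1\\ 0\leq j\leq 2n}}
=\pm\,2^n\,\det\big(f_j(y_a)\big)_{\substack{1\leq a\leq n\\ j\text{ odd}}}\ \det\big(f_j(y_a)\big)_{\substack{1\leq a\leq n+1\\ j\text{ even}}}.$$
\end{lem}

\begin{proof}
For $1\leq a\leq n$, replace the rows belonging to $y_a$ and $-y_a$ by half their difference and half their sum. This divides the determinant by $2^n$. The half-difference has entry $f_j(y_a)$ for odd $j$ and $0$ for even $j$. The half-sum has entry $0$ for odd $j$ and $f_j(y_a)$ for even $j$.

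Now put the $n$ odd columns first, and put the $n$ half-differences first. The resulting matrix is block lower triangular. Its diagonal blocks, of sizes $n$ and $n+1$, are the two matrices on the right-hand side.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Factor}]
Both sides are class functions of $h\in\U(n)\times\U(1)$. So we may assume that
$$h=\big(\diag(e^{iy_1},\dots,e^{iy_n}),\,e^{iy_{n+1}}\big).$$
Then $\iota(h)=\tau(x)$, with $x$ as in Lemma~\ref{lem:Split}, and
$$\iota'(h)=\big(\tau(y_1,\dots,y_n),\,\tau(y_1,\dots,y_{n+1})\big).$$
For $y$ in an open dense subset of $\R^{n+1}$, the denominators in Lemma~\ref{lem:Determinant} for $\Sp(n)$ and $\SO(2n+2)$ are non-zero. By Lemma~\ref{lem:Split}, the denominator for $\U(2n+1)$ at $x$ is then non-zero as well.

For such $y$, apply Lemma~\ref{lem:Split} to $f_j=\vartheta_j$ and to $f_j=e_j$, as Equation~\ref{eqn:Parity} allows. Together with Equation~\ref{eqn:Rho}, this gives
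$$K_G(t,\iota(h))=c\,K_{\Sp(n)}\big(t,\tau(y_1,\dots,y_n)\big)\,K_{\SO(2n+2)}\big(t,\tau(y_1,\dots,y_{n+1})\big),$$
where $c$ does not depend on $t$ or $y$. Letting $t\to\infty$ and using Equation~\ref{eqn:Limit}, we find that $c=1$. The right-hand side is then $K_{G'}(t,\iota'(h))$, and the identity extends to all $y$ by continuity.
\end{proof}

\section{Isospectral Stiefel Manifolds}\label{Sec:Stiefel}

In this section we prove Proposition~\ref{prop:Stiefel}. Fix $0\leq m<n$ and put $d=n-m$. Let $U_m\leq U_n$ be the standard block inclusion in any one of our three families, and write $r=|J_n|$ and $s=|J_m|$ for the two ranks. Put
$$L=J_n\cap\{0,1,\dots,2d-1\},$$
so that $|L|=r-s$. The maximal torus of $U_m$ consists of the elements $\tau(x,0)$ with $x\in\R^s$. When $U_m=\Sp(0)$ we have $s=0$, and empty determinants and products are understood to be $1$.

Both determinants in Lemma~\ref{lem:Determinant} may vanish identically on this torus, so our first task is to compute the limit of their quotient.

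\subsection{Restricting the Heat Kernel}
Put
$$w(\xi)=(1-\cos\xi)^d,$$
and for $0\leq k<d$ put
$$p_{2k}(\xi)=(1-\cos\xi)^k,\qquad p_{2k+1}(\xi)=\sin\xi\,(1-\cos\xi)^k.$$
The function $p_l$ has the parity of $l$ and vanishes at $0$ to order exactly $l$. Modulo $2\pi$, the only zero of $w$ is at $0$, and it has order $2d$. Consequently, every smooth $2\pi$-periodic function $f$ has a unique decomposition
\begin{equation}\label{eqn:Division}
f=w\cdot Rf+\sum_{l=0}^{2d-1}A_l(f)\,p_l,
\end{equation}
where the $A_l(f)$ are constants and $Rf$ is smooth and $2\pi$-periodic. Both $R$ and the $A_l$ are linear. If $f$ is even or odd, uniqueness shows that $Rf$ has the same parity as $f$, and that $A_l(f)=0$ whenever $l$ has the opposite parity.

Call $f$ \emph{admissible} if it is smooth and $2\pi$-periodic and, in addition, is odd in the symplectic case and even in the orthogonal case. For admissible $f$, only the indices $l\in L$ occur in Equation~\ref{eqn:Division}.

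\begin{lem}\label{lem:Confluent}
Let $v=(1,2,\dots,r-s)$ and $P(\epsilon)=\big(p_l(\epsilon v_b)\big)_{1\leq b\leq r-s,\ l\in L}$. Then $P(\epsilon)$ is invertible for small $\epsilon>0$. For all admissible $f_1,\dots,f_r$ and all $x\in\R^s$,
$$\lim_{\epsilon\to0^+}\frac{1}{\det P(\epsilon)}
\det\begin{pmatrix}f_j(x_a)\\ f_j(\epsilon v_b)\end{pmatrix}
=\prod_{a=1}^s w(x_a)\cdot
\det\begin{pmatrix}Rf_j(x_a)\\ A_l(f_j)\end{pmatrix}.$$
Here $j$ indexes the columns, while $a$, $b$ and $l\in L$ index the rows.
\end{lem}

\begin{proof}
We have $p_l(\xi)=\gamma_l\xi^l+O(\xi^{l+1})$ with $\gamma_l\neq0$. Hence
$$P(\epsilon)=(V+O(\epsilon))\,\diag(\epsilon^l)_{l\in L},\qquad V=(\gamma_lv_b^{\,l}).$$
Up to non-zero factors in its rows and columns, $V$ is a Vandermonde matrix in the $v_b$ (in the unitary case) or in the $v_b^2$ (in the other two cases). So $V$ is invertible. It follows that $P(\epsilon)$ is invertible for small $\epsilon>0$, and that the $l$-th row of $P(\epsilon)^{-1}$ is $O(\epsilon^{-l})$.

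By Equation~\ref{eqn:Division}, the lower block of rows satisfies
$$\big(f_j(\epsilon v_b)\big)=P(\epsilon)\,\big(A_l(f_j)\big)+O(\epsilon^{2d}).$$
Dividing the determinant by $\det P(\epsilon)$ amounts to multiplying this block on the left by $P(\epsilon)^{-1}$. Its entries then become $A_l(f_j)+O(\epsilon^{2d-l})$, and these tend to $A_l(f_j)$ because $l<2d$.

In the limiting matrix, subtract $p_l(x_a)$ times row $l$ from row $a$, for all $l\in L$ and all $a$. By Equation~\ref{eqn:Division}, the entries of row $a$ become $w(x_a)\,Rf_j(x_a)$.
\end{proof}

\begin{lem}\label{lem:Restriction}
Let $\rho$ be half the sum of the positive roots of $U_n$. There is a constant $c\neq0$, independent of $t$ and $x$, such that for almost all $x\in\R^s$,
$$K_{U_n}(t,\tau(x,0))=
\frac{c\,e^{t\|\rho\|^2}}{\det\big(e_k(x_a)\big)_{1\leq a\leq s,\ k\in J_m}}\,
\det\begin{pmatrix}R\vartheta_j(x_a)\\ A_l(\vartheta_j)\end{pmatrix}_{j\in J_n}.$$
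\end{lem}

\begin{proof}
The functions $e_j$ with $j\in J_n$ form a basis of the space of admissible trigonometric polynomials of degree at most $n$. The $r$ functions
$$w\,e_k\quad(k\in J_m),\qquad p_l\quad(l\in L)$$
lie in this space. They are linearly independent by the uniqueness in Equation~\ref{eqn:Division}, so they form another basis. Using this basis in the denominator in Lemma~\ref{lem:Determinant} changes only the constant.

Now $R(we_k)=e_k$, $A_l(we_k)=0$, $Rp_l=0$ and $A_{l'}(p_l)=\delta_{ll'}$. So for the new basis the limit in Lemma~\ref{lem:Confluent} is
$$\prod_{a=1}^sw(x_a)\cdot\det\big(e_k(x_a)\big)_{k\in J_m},$$
which is non-zero for almost all $x$. For such $x$, evaluate Lemma~\ref{lem:Determinant} at $(x,\epsilon v)$, divide the numerator and the denominator by $\det P(\epsilon)$, and let $\epsilon\to0$. The factors $\prod_a w(x_a)$ cancel, and the formula follows from the continuity of $K_{U_n}(t,\cdot)$.
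\end{proof}

\subsection{The Heat Trace as a Determinant}
For $k\in J_m$, define
$$B_k(f)=\int_{-\pi}^{\pi}e_k(\xi)\,Rf(\xi)\,d\xi.$$
Let $D_{U_n}(t)$ be the $r\times r$ matrix
$$D_{U_n}(t)=\begin{pmatrix}B_k(\vartheta_j)\\ A_l(\vartheta_j)\end{pmatrix},$$
with columns indexed by $j\in J_n$ and rows indexed by $k\in J_m$ and $l\in L$.

\begin{lem}\label{lem:Trace}
There is a constant $c\neq0$, independent of $t$, such that
$$Z_{U_n/U_m}(t)=c\,e^{t\|\rho\|^2}\det D_{U_n}(t).$$
\end{lem}

\begin{proof}
By Appendix~\ref{App:Roots}, the Weyl denominator of $U_m$ is a non-zero constant multiple of the real function $\det(e_k(x_a))_{k\in J_m}$. So Lemma~\ref{lem:Average} and Weyl's integration formula give
$$Z_{U_n/U_m}(t)=c_1\int_{[-\pi,\pi]^s}K_{U_n}(t,\tau(x,0))\,\det\big(e_k(x_a)\big)^2\,dx$$
with $c_1>0$. By Lemma~\ref{lem:Restriction}, this equals
$$c_2\,e^{t\|\rho\|^2}\int_{[-\pi,\pi]^s}\det\big(e_k(x_a)\big)\,
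\det\begin{pmatrix}R\vartheta_j(x_a)\\ A_l(\vartheta_j)\end{pmatrix}dx$$
with $c_2\neq0$. Expand the first determinant as a sum over permutations, and carry out the integration over $x_a$ inside row $a$ of the second. After reordering the rows, each of the $s!$ terms equals $\det D_{U_n}(t)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Stiefel}]
The operator $R$ and the functionals $A_l$ and $B_k$ depend only on $d$, $l$ and $k$, and not on the family of groups. By Equation~\ref{eqn:Parity} and the remarks after Equation~\ref{eqn:Division}, we have $A_l(\vartheta_j)=0$ unless $l\equiv j \pmod 2$, and $B_k(\vartheta_j)=0$ unless $k\equiv j\pmod 2$.

So if we sort the rows and columns of $D_{\U(2n+1)}(t)$ by the parity of their indices, the matrix becomes block diagonal. The odd block has $m+d=n$ rows and $n$ columns, and it is $D_{\Sp(n)}(t)$. The even block has $m+1+d=n+1$ rows and $n+1$ columns, and it is $D_{\SO(2n+2)}(t)$. Hence
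$$\det D_{\U(2n+1)}(t)=\pm\det D_{\Sp(n)}(t)\,\det D_{\SO(2n+2)}(t),$$
with a sign independent of $t$. The proposition now follows from Lemma~\ref{lem:Trace} and Equation~\ref{eqn:Rho}.
\end{proof}

\appendix

\section{Root Systems of the Classical Groups}\label{App:Roots}

We list the data used above; see \cite[Ch.~V and VI]{BtD} or \cite[Lecture 24]{FH}. In each case the coordinates $x_1,\dots,x_r$ are orthonormal for the metric of Equation~\ref{eqn:Metrics}, and the characters of the maximal torus are the maps $\tau(x)\mapsto e^{i\langle\mu,x\rangle}$ with $\mu\in\Z^r$. We write $\doteq$ for equality up to a non-zero constant factor. The determinantal expressions for $\varpi$ are instances of Vandermonde's formula.

\subsection{The Group $\U(2n+1)$}
Here $r=2n+1$ and $\tau(x)=\diag(e^{ix_1},\dots,e^{ix_r})$. The positive roots are $x_a-x_b$ for $a<b$.
\begin{itemize}
\item $\rho=(n,n-1,\dots,-n)$.
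\item $\varpi(\mu)=\prod_{a<b}(\mu_a-\mu_b)\doteq\det(\mu_a^{\,j})_{j=0,1,\dots,2n}$.
\item $\delta(x)\doteq\det(e^{ikx_a})_{-n\leq k\leq n}\doteq\det(e_j(x_a))_{j=0,1,\dots,2n}$.
\item The Killing form of $\mathfrak{su}(2n+1)$ is $(4n+2)\Tr(XY)$.
\end{itemize}

\subsection{The Group $\Sp(n)$}
Here $r=n$ and
$$\tau(x)=\diag(e^{ix_1},\dots,e^{ix_n},e^{-ix_1},\dots,e^{-ix_n}).$$
The positive roots are $2x_a$, together with $x_a\pm x_b$ for $a<b$.
\begin{itemize}
\item $\rho=(n,n-1,\dots,1)$.
\item $\varpi(\mu)\doteq\prod_a\mu_a\prod_{a<b}(\mu_a^2-\mu_b^2)\doteq\det(\mu_a^{\,j})_{j=1,3,\dots,2n-1}$.
\item $\delta(x)\doteq\det(\sin kx_a)_{1\leq k\leq n}=\det(e_j(x_a))_{j=1,3,\dots,2n-1}$.
\item The Killing form is $(2n+2)\Tr(XY)$.
\end{itemize}

\subsection{The Group $\SO(2n+2)$}
Here $r=n+1$ and $\tau(x)=\diag(e^{ix_1},\dots,e^{ix_r})_\R$. The positive roots are $x_a\pm x_b$ for $a<b$.
\begin{itemize}
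\item $\rho=(n,n-1,\dots,0)$.
\item $\varpi(\mu)=\prod_{a<b}(\mu_a^2-\mu_b^2)\doteq\det(\mu_a^{\,j})_{j=0,2,\dots,2n}$.
\item $\delta(x)\doteq\det(\cos kx_a)_{0\leq k\leq n}=\det(e_j(x_a))_{j=0,2,\dots,2n}$.
\item The Killing form is $2n\Tr(XY)$.
\end{itemize}

\end{document}
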